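# Essential minimum and obstruction degrees in tori: the dependence on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Philippon and Sombra bounded from below the height on a translate of a subtorus of $\mathbb G_m^N$ in terms of its obstruction degree, with the constant $N^{-3/2}2^{-N}$. We show that the best constant is exactly $1/\lceil N/2\rceil$, for every number field of definition. We then extend the inequality to the essential minimum of arbitrary subvarieties, with a constant $cN^{-8}$, where $c$ is absolute. The same method gives the effective Bogomolov bound conjectured by Amoroso and David, with a constant polynomial in $N$.

## 1. Introduction and results

Lower bounds for heights on a subvariety of a torus are arithmetic when the subvariety is a translate of a subtorus, and geometric otherwise. In both cases the expected bound is inversely proportional to an obstruction degree. This text studies how the factor of proportionality depends on the dimension.

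We embed $\mathbb G_m^N$ in $\mathbb P^N$ by $x\mapsto(1:x_1:\dots:x_N)$ and write $\hat h$ for the Weil height. A *variety* is an irreducible closed subvariety $X\subset\mathbb G_m^N$ over $\overline{\mathbb Q}$. Its degree and its normalized height $\hat h(X)$ are those of its closure in $\mathbb P^N$. We put
$$\hat\mu^{\rm abs}(X)=\inf_{x\in X}\hat h(x),\qquad \hat\mu^{\rm ess}(X)=\inf\{\vartheta:\ \{x\in X:\hat h(x)\le\vartheta\}\text{ is dense in }X\}.$$
For $X\subsetneq Y$, the *obstruction degree* $\omega(X;Y)$ is the least degree of an effective divisor of $Y$, defined over $\overline{\mathbb Q}$, that contains $X$. Let $V_X$ be the smallest translate of a subtorus containing $X$, and $U_X$ the smallest translate by a torsion point containing $X$. For a number field $K$, let $m(K)$ be the least positive height of an element of $K^\times$.

If $X\ne U_X$ is a translate of a subtorus defined over $K$, the main theorem of Philippon and Sombra [PS08] states that
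$$\hat\mu^{\rm abs}(X)\ \ge\ c_1(N)\,m(K)\,\frac{\deg U_X}{\omega(X;U_X)},\qquad c_1(N)=N^{-3/2}2^{-N}.\tag{1.1}$$
For the other varieties, Amoroso and David proposed the following.

**Conjecture 1.1** ([AD03, Conj. 1.2]). *There is $c(N)>0$ such that $\hat\mu^{\rm ess}(X)\ge c(N)\deg V_X/\omega(X;V_X)$ whenever $X\neq V_X$.*

They obtained bounds of this shape up to logarithmic factors. Amoroso and Viada [AV09] gave explicit ones, which lose a power of $N\log(N\omega)$ whose exponent grows with $N$.

Our first result settles the constant in (1.1).

**Theorem 1.2.** *Let $X\ne U_X$ be a translate of a subtorus, defined over a number field $K$, and put $p=\dim U_X$. Then*
$$\hat\mu^{\rm abs}(X)\ \ge\ \frac{m(K)}{\min(p,\,N+1-p)}\cdot\frac{\deg U_X}{\omega(X;U_X)}.$$
*For every $K$ and all $1\le p\le N$, equality holds for some $X$. In particular, the best constant in (1.1) is $1/\lceil N/2\rceil$.*

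The constant remains optimal when $\dim X$ is also prescribed, except possibly for points with $U_X=\mathbb G_m^N$ (Proposition 5.1). Our second result removes the hypothesis that $X$ is a translate.

**Theorem 1.3.** *There is an absolute constant $c>0$ such that the following holds for every $N$ and every variety $X\subset\mathbb G_m^N$.*

*(a) If $X\ne V_X$ and $q=\dim V_X$, then*
$$\hat\mu^{\rm ess}(X)\ge \frac{c}{q^{8}}\cdot\frac{\deg V_X}{\omega(X;V_X)}.$$

*(b) If $X\ne U_X$ is defined over a number field $K$ and $p=\dim U_X$, then*
$$\hat\mu^{\rm ess}(X)\ge \frac{c\,m(K)}{p^{8}}\cdot\frac{\deg U_X}{\omega(X;U_X)}.$$

Thus Conjecture 1.1 holds with $c(N)=cN^{-8}$. The constant cannot exceed $(\log 2)/N$ (Example 5.2), so its decay is really polynomial. We have not found the best exponent in Theorem 1.3: it lies between $1$ and $8$. We also prove no new lower bound for $m(K)$, so Lehmer's problem is untouched.

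When $K$ is totally real or abelian over $\mathbb Q$, one has $m(K)\ge(\log5)/12$ by Schinzel [Sch73] and Amoroso–Dvornicich [ADv00]. Theorem 1.3(b) then gives the following statement, obtained in [PS08] for translates with an exponentially small constant.

**Corollary 1.4.** *If a variety $X\ne U_X$ is defined over a totally real or abelian number field, then $\hat\mu^{\rm ess}(X)\ge c'N^{-8}\deg U_X/\omega(X;U_X)$, with $c'>0$ absolute.*

We also improve the Bertrand-type bound of [PS08] (see [Ber95]), whose constant was $2^{-N}N^{-2}$.

**Corollary 1.5.** *In the setting of Theorem 1.2, put $n=\dim X$ and $k=p-n$. Then*
$$\hat\mu^{\rm abs}(X)\ge m(K)\Big(\frac{n!\,\deg U_X}{p!\,\deg X}\Big)^{1/k}\ge\frac{m(K)}{p}\Big(\frac{\deg U_X}{\deg X}\Big)^{1/k}.$$

For Theorem 1.2 we keep the reduction to binomials of [PS08]. We replace the Euclidean norm used there by the norm attached to the polytope of $U_X$, and compare that norm with degrees by the divergence theorem.

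For Theorem 1.3 we reduce to curves and prove that their small points equidistribute at the scale of their height. The arithmetic input is the variational principle of Szpiro, Ullmo and Zhang [SUZ97], in the form Autissier [Aut01] gave it on curves. Its use as an energy estimate follows [FRL06] and [CL10, §3.4]. Quantitative forms of Bilu's theorem [Bil97] at a fixed scale are in [DNS17]. We average the energy estimate over Gaussian characters and integrate the result along a heat flow, which keeps all losses polynomial in the dimension.

In §2 we study obstruction degrees in tori, and in §3 small points on curves. The lower bounds are proved in §4, and their optimality is treated in §5. All constants implied by $\ll$, $\gg$ and $O$ in §§2–4 are absolute.

## 2. Obstruction degrees in tori

### 2.1. The geometric situation

Let $Y\subset\mathbb G_m^N$ be a translate of a subtorus, of dimension $p\ge1$. After choosing an origin $y\in Y$, we identify $\mathbb G_m^p$ with $Y$ by
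$$t\longmapsto x=(y_1t^{b_1},\dots,y_Nt^{b_N}),$$
where $b_1,\dots,b_N$ generate $\mathbb Z^p$. Put $b_0=0$ and $Q=\operatorname{conv}(b_0,\dots,b_N)$.

Every effective divisor of $Y$ is the divisor of a Laurent polynomial $F(t)$, whose Newton polytope $P$ does not depend on $y$. The Bernstein–Kushnirenko theorem gives (see [PS08, §2])
$$\deg Y=p!\operatorname{Vol}(Q),\qquad \deg(\operatorname{div}F)=\operatorname{MV}(P,Q,\dots,Q),$$
where the mixed volume is normalized by $\operatorname{MV}(Q,\dots,Q)=p!\operatorname{Vol}(Q)$.

Let $\|\cdot\|_Q$ be the norm on $\mathbb R^p$ with unit ball $Q-Q$. Let $D(F)$ be the diameter of $P$ for this norm, and put $\kappa=\min(p,N+1-p)$.

**Proposition 2.1.** *For every $\lambda\in\mathbb R^p$ we have $\|\lambda\|_Q\deg Y\le\kappa\operatorname{MV}([0,\lambda],Q,\dots,Q)$.*

With $p$ in place of $\kappa$, this is the classical bound of a volume by a longest chord times the area of a shadow.

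*Proof.* By duality there is an affine function $\ell$ with $0\le\ell\le1$ on $Q$ and $\ell(\lambda)-\ell(0)=\|\lambda\|_Q$. Triangulate $\partial Q$ using only vertices of $Q$. Each $(p-1)$-simplex $S$ has vertices $b_i$, $i\in I_S$, where $I_S\subset\{0,\dots,N\}$ has $p$ elements. Let $n_S$ be its outer normal, of length $\operatorname{Vol}_{p-1}(S)$.

The divergence theorem, applied to the vector fields $\lambda$ and $\ell\cdot\lambda$, gives
$$\sum_S\langle\lambda,n_S\rangle=0,\qquad p\operatorname{Vol}(Q)\,\|\lambda\|_Q=\sum_S\langle\lambda,n_S\rangle\sum_{i\in I_S}\ell(b_i).$$
For any two simplices, $I_S\setminus I_{S'}$ has at most $\kappa$ elements. So the inner sums all lie in an interval of length $\kappa$. Subtracting its midpoint, we obtain
$$p\operatorname{Vol}(Q)\,\|\lambda\|_Q\le\frac\kappa2\sum_S|\langle\lambda,n_S\rangle|.$$
We conclude by Cauchy's formula $\operatorname{MV}([0,\lambda],Q,\dots,Q)=\frac{(p-1)!}2\sum_S|\langle\lambda,n_S\rangle|$. ∎

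**Corollary 2.2.** *If $X\subsetneq Y$ and $\operatorname{div}F$ realizes $\omega(X;Y)$, then $D(F)\le\kappa\,\omega(X;Y)/\deg Y$.*

*Proof.* If $\lambda\in P-P$, then $P$ contains a translate of $[0,\lambda]$. Apply Proposition 2.1 and the monotonicity of mixed volumes. ∎

### 2.2. Heights

**Lemma 2.3.** *If $x\in Y$ has coordinates $t$ with respect to the origin $y$, then $\hat h(t^\lambda)\le\|\lambda\|_Q\,(\hat h(x)+\hat h(y))$ for all $\lambda\in\mathbb Z^p$.*

*Proof.* Write $\lambda=\|\lambda\|_Q\sum_{i=0}^N(\alpha_i-\alpha_i')b_i$, with probability vectors $\alpha,\alpha'$. Put $x_0=y_0=1$ and $\ell_v(x)=\sum_i(\alpha_i-\alpha'_i)\log|x_i|_v$. Then $\log|t^\lambda|_v=\|\lambda\|_Q(\ell_v(x)-\ell_v(y))$, and
$$\max(\ell_v(x),0)\le\max_i\log|x_i|_v-\sum_i\alpha_i'\log|x_i|_v.$$
By the product formula, the right side sums over the places, with the usual weights, to $\hat h(x)$. Exchanging $\alpha$ and $\alpha'$ treats $-\ell_v(y)$ in the same way. ∎

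We use three results on projective varieties over number fields. Heights and arithmetic intersection numbers are divided by the degree of the field.

**(A)** [Zha95] For a variety $X$ of dimension $d$,
$$\hat\mu^{\rm ess}(X)\le\hat h(X)/\deg X\le(d+1)\hat\mu^{\rm ess}(X).$$

**(B)** [CLT09, Thm. 1.4] Let $\bar L,\bar M$ be line bundles with integrable adelic metrics on an integral projective variety of dimension $d$, and let $s\neq0$ be a global section of $M$. Then
$$\bar L^d\cdot\bar M=h_{\bar L}(\operatorname{div}s)-\sum_v\int\log\|s\|_v\,c_1(\bar L)_v^d.$$

**(C)** [Aut01, Prop. 3.3.3], [CL06, Prop. 4.1] Let $\bar L$ be an ample line bundle with an integrable adelic metric on a smooth projective geometrically connected curve. The metric need not be semipositive. Every sequence of distinct algebraic points $t_n$ satisfies
$$\liminf h_{\bar L}(t_n)\ge\bar L^2/(2\deg L).$$

**Lemma 2.4.** *Let $X$ be a variety of dimension $d\ge1$, and let $\rho>0$. There is a curve $C\subset X$ with $V_C=V_X$ and $\hat\mu^{\rm ess}(C)<(d+1)\hat\mu^{\rm ess}(X)+\rho$.*

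*Proof.* By (A) and induction, it suffices to find, when $d\ge2$, a variety $Z\subset X$ of dimension $d-1$ such that $V_Z=V_X$ and $\hat h(Z)/\deg Z$ exceeds $\hat h(X)/\deg X$ by arbitrarily little.

Forms of degree $n$ whose coefficients are roots of unity are Zariski dense among all forms of degree $n$. So we may take such a form $G$ to be general. By Bertini's theorem, it cuts on $\overline X$ a reduced irreducible divisor $\overline Z$ that meets the torus. We have $\deg Z=n\deg X$, and (B) gives
$$\hat h(Z)\le n\,\hat h(X)+\deg X\cdot\log\binom{n+N}{N}.$$
This is the required height bound when $n$ is large.

Let $X'$ be the normalization of $\overline X$. The preimage $Z'$ of $\overline Z$ is also irreducible, by Bertini's theorem. Finitely many prime divisors of $X'$ lie outside the torus, and they have positive dimension. As $Z'$ is ample and general, it meets each of them at a smooth point of $X'$ lying on no other.

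A character that is not constant on $X$ vanishes along one of these divisors, hence at a point of $Z'$. It is therefore not constant on $Z$. Thus $V_Z=V_X$. ∎

## 3. Small points on curves

Let $q\ge2$, and let $C\subset\mathbb G_m^q$ be a curve on which no nontrivial character is constant. Fix a Euclidean norm $\|\cdot\|_E$ on the space $\mathbb R^q$ of exponents and a number $\varepsilon>0$. Put $\mathsf h(a)=\varepsilon\|a\|_E$. Throughout this section we assume that $C$ contains a sequence of distinct points $t_n$ with
$$\hat h(t_n^a)\le\mathsf h(a)\qquad\text{for all }n\text{ and all }a\in\mathbb Z^q.\tag{3.1}$$

**Proposition 3.1.** *Let $F\ne0$ be a Laurent polynomial over $\overline{\mathbb Q}$ that vanishes on $C$. If its Newton polytope has diameter at most $L$ for $\|\cdot\|_E$, then $\varepsilon L\gg q^{-5}(\log q)^{-2}$.*

### 3.1. The limit measure

Take a number field $K'$ over which $C$ and $F$ are defined, and let $\mathcal C$ be the smooth projective model of $C$. For each point $\xi\in\mathcal C(\overline{\mathbb Q})$ outside the torus, define a nonzero linear form $w_\xi$ on $\mathbb R^q$ by $\langle a,w_\xi\rangle=\operatorname{ord}_\xi t^a$. These finitely many forms span the dual space, because no character is constant on $C$. Put
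$$\deg(a)=\tfrac12\sum_\xi|\langle a,w_\xi\rangle|.$$
For integral $a$ this is the degree of the function $t^a$.

Let $\mathcal S$ be the disjoint union, over the complex embeddings of $K'$, of the Riemann surfaces obtained from $\mathcal C$ by removing the points $\xi$. Integrals of forms and currents on $\mathcal S$ are divided by $[K':\mathbb Q]$.

On $\mathcal S$, write $t=\exp(u+i\theta)$. Here $u$ takes values in the dual space and $\theta$ in $\mathbb T=(\mathbb R/2\pi\mathbb Z)^q$. The map $u$ is proper and harmonic, and $*du=d\theta$ for the Hodge star. We put
$$dd^c=\tfrac1{2\pi}\,d*d,\qquad u_a=\langle a,u\rangle,\qquad \nu_a=\tfrac12\,dd^c|u_a|\ge0 .$$
For a family of $1$-forms $\alpha=(\alpha_j)$ we write $|\alpha|^2=\sum_j\alpha_j\wedge*\alpha_j$ and $\|\alpha\|_2^2=\int|\alpha|^2$.

Lift the $t_n$ to $\mathcal C$. Their conjugates over $\mathbb Q$ define probability measures on $\mathcal S$, which give the same mass to every component. By (3.1), the mean of $|u_a|$ for these measures is at most $2\mathsf h(a)$. They are therefore tight. After passing to a subsequence, they converge to a probability measure $\nu$ on $\mathcal S$.

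**Lemma 3.2.** *For $a,b\in\mathbb R^q$ and real $f\in C_c^\infty(\mathcal S)$:*

*(i) $\int|u_a|\,d\nu\le2\mathsf h(a)$;*

*(ii) $\big|\int f\,d\nu_a-\deg(a)\int f\,d\nu\big|^2\le\deg(a)\,\mathsf h(a)\,\|df\|_2^2$;*

*(iii) $\int|u_b|\,d\nu_a\le2(\deg(a)+\deg(b))(\mathsf h(a)+\mathsf h(b))$.*

*Proof.* The measure $\nu_a$ depends continuously on $a$ in the vague topology. By homogeneity and approximation, we may thus assume that $a$ and $b$ are nonzero and integral. Assertion (i) follows from the construction of $\nu$.

Let $\bar L_a$ be the pull-back by $t^a:\mathcal C\to\mathbb P^1$ of $\mathcal O(1)$ with its canonical metric. It has degree $\deg(a)$ and self-intersection $0$, and its curvature on $\mathcal S$ is $\nu_a$.

To prove (ii), we may assume that $f$ is invariant under complex conjugation. Indeed, symmetrizing $f$ preserves the left side and does not increase $\|df\|_2$. Multiply the archimedean metric of $\bar L_a$ by $e^{-sf}$, with $s\in\mathbb R$, and apply (C):
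$$\mathsf h(a)+s\int f\,d\nu\ \ge\ \frac1{2\deg(a)}\Big(2s\int f\,d\nu_a-\frac{s^2}{2\pi}\|df\|_2^2\Big).$$
Optimizing in $s$ gives (ii).

Next, (C) applied to $\bar L_a+\bar L_b$ gives
$$\bar L_a\cdot\bar L_b\le(\deg(a)+\deg(b))(\mathsf h(a)+\mathsf h(b)).$$
Apply (B) to the section of $\bar L_b$ whose norms are $1/\max(1,|t^b|_v)$. All the terms are nonnegative, so $\int\max(u_b,0)\,d\nu_a\le\bar L_a\cdot\bar L_b$. Adding the same inequality for $-b$ proves (iii). ∎

### 3.2. Approximate invariance

Let $e_1,\dots,e_q$ be any real basis of the space of exponents. It gives coordinates $v_i=\langle e_i,v\rangle$ on the dual space, local coordinates $\theta_i$ on $\mathbb T$, and derivations $\partial_i$. In this subsection, $|v|$ is the Euclidean norm in these coordinates.

Fix a nonempty set $I\subset\{1,\dots,q\}$. Write $v=v'+v''$, where $v'$ retains the coordinates in $I$. Put
$$A=\sum_{w'_\xi\ne0}\frac{w'_\xi\,{}^t w'_\xi}{|w_\xi'|},\qquad H=\Big(\sum_{i\in I}\mathsf h(e_i)^2\Big)^{1/2}.$$
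The functions on $\mathbb T$ considered below may depend on the component of $\mathcal S$.

**Lemma 3.3.** *Suppose that*
$$\sum_{i=1}^q\mathsf h(e_i)^2\le1,\qquad \sum_\xi|w_\xi|\le B,\qquad \sum_\xi|w''_\xi|\le\beta^4B,$$
*with $0<\beta\le1$. Let $\phi$ be a smooth real function on $\mathbb T$ whose derivative tensors of orders $1,2,3$ have Hilbert–Schmidt norm $O(1)$ everywhere. Then*
$$\Big|\sum_{i,j\in I}A_{ij}\int(\partial_i\partial_j\phi)(\theta)\,d\nu\Big|\ll B(\sqrt H+\beta).$$

*Proof. Step 1: localization.* The function $\Psi(v)=\sqrt{R^2+|v|^2}$ is convex and its gradient has norm at most $1$. Its Hessian is $\gg1/R$ on $|v|\le2R$. Stokes' theorem, applied outside small discs around the points $\xi$, gives $\int dd^c\Psi(u')\le\sum_\xi|w'_\xi|$, and likewise for $u''$.

Take $R=1$ for $u'$ and $R=\beta^{-2}$ for $u''$. On the compact set $\Omega=\{|u'|\le2,\ |u''|\le2\beta^{-2}\}$ we obtain
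$$\int_\Omega|du'|^2\ll B,\qquad\int_\Omega|du''|^2\ll\beta^2B.\tag{3.2}$$
The same bounds hold for $d\theta'$ and $d\theta''$.

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\eta_1=\zeta(|u'|)$, $\eta_2=\zeta(\beta^2|u''|)$ and $\eta=\eta_1\eta_2$. For all $i,j$, put $\phi_j=(\partial_j\phi)(\theta)$ and $g_{ij}=\eta\,(\partial_i\partial_j\phi)(\theta)$. By (3.2),
$$\sum_{i,j}\|dg_{ij}\|_2^2\ll B.\tag{3.3}$$

*Step 2: averaging over characters.* Let $a=\sum_{i\in I}a_ie_i$, where the $a_i$ are independent standard Gaussian variables. Let $b$ be an independent copy of $a$. For $i,j\in I$,
$$\mathbb E|\langle a,v\rangle|=\sqrt{\tfrac2\pi}\,|v'|,\qquad \mathbb E\big[(a_ia_j-\delta_{ij})|\langle a,v\rangle|\big]=\sqrt{\tfrac2\pi}\,\frac{v_iv_j}{|v'|},\tag{3.4}$$
the last quotient being $0$ if $v'=0$. Moreover $\mathbb E\,\mathsf h(a)^2=H^2$ and $\mathbb E\deg(a)^2\le B^2$.

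Lemma 3.2(i) gives $\int|u'|\,d\nu\ll H$, and similarly $\int|u''|\,d\nu\ll1$. Hence $\int(1-\eta)\,d\nu\ll H+\beta^2$. The matrix $A$ has Hilbert–Schmidt norm at most $B$, and $H\le1$. It therefore suffices to bound $\sum_{i,j\in I}A_{ij}\int g_{ij}\,d\nu$.

Apply Lemma 3.2(ii) to $f_a=\sum_{i,j\in I}(a_ia_j-\delta_{ij})g_{ij}$, which satisfies $\mathbb E\|df_a\|_2^2\ll B$ by (3.3). Take expectations and use (3.4) and the Cauchy–Schwarz inequality. With $\chi=u'/|u'|$, this gives
$$\Big|\sum_{i,j\in I}A_{ij}\int g_{ij}\,d\nu+\frac J{2\pi}\Big|\ll B\sqrt H,\qquad J=\sum_{i,j\in I}\int dg_{ij}\wedge*d(u_i\chi_j).$$
The integration by parts is legitimate because $u_i\chi_j$ is locally Lipschitz. The set $\{u'=0\}$ has area zero, since each $u_i$ is harmonic and nonconstant on every component.

*Step 3: the variation of $\chi$.* Where $u'\neq0$, harmonicity gives
$$|u'|^2|d\chi|^2=|du'|^2-\big|d|u'|\big|^2=2\pi|u'|\,dd^c|u'|.$$
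By (3.4) and Lemma 3.2(iii), it follows that
$$\big\|\,|u'|\,d\chi\big\|_2^2\ll\mathbb E\int|u_b|\,d\nu_a\ll BH.\tag{3.5}$$

*Step 4: the bound for $J$.* Almost everywhere, $*d(u_i\chi_j)=\chi_j\,d\theta_i+u_i*d\chi_j$. The second term contributes $O(B\sqrt H)$ to $J$, by (3.3) and (3.5).

For the first term, differentiate the identity $\sum_{i=1}^qg_{ij}\,d\theta_i=\eta\,d\phi_j$:
$$\sum_{i\in I}dg_{ij}\wedge d\theta_i=\eta_2\,d\eta_1\wedge d\phi_j+\eta_1\,d\eta_2\wedge d\phi_j-\sum_{i\notin I}dg_{ij}\wedge d\theta_i .$$
Multiply by $\chi_j$, sum over $j\in I$ and integrate. The last two terms contribute $O(\beta B)$, by (3.2), (3.3) and $|\chi|=1$.

On the support of $d\eta_1$ we have $|u'|\ge1$. So the form $\chi_j\eta_2\phi_j\,d\eta_1$ is smooth with compact support, and Stokes' theorem gives
$$\sum_{j\in I}\int\chi_j\eta_2\,d\eta_1\wedge d\phi_j=\sum_{j\in I}\int\phi_j\,d(\chi_j\eta_2)\wedge d\eta_1 .$$
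By (3.2) and (3.5), this is $O\big((\sqrt{BH}+\beta\sqrt B)\sqrt B\big)$. Hence $|J|\ll B(\sqrt H+\beta)$. ∎

### 3.3. Equidistribution at the scale of the height

Let $G$ be a standard Gaussian vector in the dual space, for the norm dual to $\|\cdot\|_E$.

**Proposition 3.4.** *Suppose that $\varepsilon\le1/q$. Let $f:\mathbb T\to[0,1]$ be measurable, and let $\bar f$ be its Haar mean, averaged over the components of $\mathcal S$. Then*
$$\Big|\int\mathbb E f(\theta+G)\,d\nu-\bar f\Big|\ll q^2\sqrt\varepsilon\,\log(1/\varepsilon).$$

*Proof.* We first choose a basis in which
$$\sum_\xi\frac{w_\xi\,{}^tw_\xi}{|w_\xi|}=\mathrm{Id},\qquad\text{so that}\qquad\sum_\xi|w_\xi|=q.\tag{3.6}$$
This is Petty's position [Pet61]. Since the $w_\xi$ span, the function $T\mapsto\sum_\xi|Tw_\xi|$ attains a minimum on $\mathrm{SL}_q(\mathbb R)$. The first-order condition there is (3.6), up to a scalar that we remove by rescaling.

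Condition (3.6) is invariant under orthogonal changes of basis. So we may also assume that the $e_i$ are orthogonal for $\|\cdot\|_E$. With $\sigma_i=\|e_i\|_E$, the covariance of $G$ is $\Sigma_0=\operatorname{diag}(\sigma_i^2)$.

Put $\tau=\varepsilon^2\le\frac14$. For $r>0$, define
$$s_i=\sqrt{\sigma_i^2+r^2},\qquad I_r=\{i:\tau\sigma_i\le r\}.$$
Let $\Pi_r$ be the projection on the coordinates in $I_r$, and write $v'=\Pi_rv$. Let $|v|_r=(\sum_iv_i^2/s_i^2)^{1/2}$ be the norm attached to the basis $(e_i/s_i)$. Put
$$A_r=\sum_{w_\xi'\neq0}\frac{w'_\xi\,{}^tw'_\xi}{|w'_\xi|_r},\qquad\Sigma_r=\Sigma_0+2\int_0^rA_{r'}\,dr'.$$
Since $|w_\xi'|_r\le|w_\xi|/r$, condition (3.6) gives $A_r\ge r\Pi_r$ as quadratic forms. Therefore
$$\Sigma_r\ge\operatorname{diag}\big(\sigma_i^2+\max(0,r^2-\tau^2\sigma_i^2)\big)\ge\tfrac12\operatorname{diag}(s_i^2).\tag{3.7}$$

Let $\phi_r$ be the convolution of $f$ with the centered Gaussian law of covariance $\Sigma_r$. Then $\phi_0=\mathbb Ef(\cdot+G)$. By (3.7), $\phi_r$ tends uniformly to the Haar mean of $f$ as $r\to\infty$. Except at finitely many $r$,
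$$\partial_r\phi_r=\sum_{i,j}(A_r)_{ij}\,\partial_i\partial_j\phi_r .$$
This vanishes when $I_r$ is empty.

When $I_r$ is not empty, we apply Lemma 3.3 in the basis $(e_i/s_i)$. The operator in that lemma is then exactly $\sum(A_r)_{ij}\partial_i\partial_j$. We check the hypotheses.

By (3.7), in the new coordinates $\phi_r$ is the convolution of a function bounded by $1$ with the Gaussian law of covariance $\frac12\mathrm{Id}$. Bessel's inequality for Hermite polynomials bounds the Hilbert–Schmidt norm of its $k$-th derivative by $\sqrt{2^kk!}$. Also $\sum_i\mathsf h(e_i/s_i)^2\le q\varepsilon^2\le1$. By (3.6) we may take
$$B=\frac qr,\qquad\beta=\max_{i\notin I_r}\Big(\frac r{\sigma_i}\Big)^{1/4},$$
with $\beta$ arbitrarily small if $I_r$ contains every index. Finally, $\sqrt H\le\sqrt\varepsilon\sum_{i\in I_r}\min(1,\sigma_i/r)^{1/2}$.

Integrating the conclusion of the lemma over $r$, we get
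$$\Big|\int\phi_0\,d\nu-\bar f\Big|\ll q\sum_{i=1}^q\Big(\sqrt\varepsilon\int_{\tau\sigma_i}^\infty\min\Big(1,\frac{\sigma_i}r\Big)^{1/2}\frac{dr}r+\int_0^{\tau\sigma_i}\Big(\frac r{\sigma_i}\Big)^{1/4}\frac{dr}r\Big).$$
The right side equals $q^2\big(\sqrt\varepsilon\,(\log(1/\tau)+2)+4\tau^{1/4}\big)$, which gives the result. ∎

### 3.4. Proof of Proposition 3.1

Rescaling $\|\cdot\|_E$ does not change the product $\varepsilon L$, so we may assume that $L=1/(100q)$. We may also assume that $\varepsilon\le1/q$, since otherwise we are done. After multiplying $F$ by a monomial, its Newton polytope contains $0$. In this subsection $|\cdot|$ is the norm dual to $\|\cdot\|_E$, extended to $\mathbb C^q$.

We construct a test function that has small mean but is large near the zeros of $F$. Fix a complex embedding of $K'$. Put $\psi(z)=\log|F(\exp z)|$, and let $Z\subset\mathbb C^q$ be the zero set of $F\circ\exp$.

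The mean of $\psi(u+i\theta)$ over $\theta\in\mathbb T$ is the Ronkin function $N_F(u)$. It is convex, with gradients in the Newton polytope [PR04], so it is $L$-Lipschitz. As $\psi\le O_F(1+|u|)$, the mean of $|\psi|$ over $\theta$ also grows at most linearly in $u$.

Let $\Gamma=G_1+iG_2$, where $G_1,G_2$ are independent copies of $G$. The function $M(z,s)=\mathbb E\,\psi(z+s\Gamma)$ is smooth for $s>0$. Put
$$n(z)=s\,\partial_sM(z,s)\big|_{s=\sqrt q}.$$
This function is $2\pi$-periodic in $\theta$ and has three properties.

1. **$n\ge1$ on $Z$.** For $z\in Z$, Jensen's formula on the complex lines through $z$ shows that $M(z,s)-\log s$ is nondecreasing in $s$.

2. **$n\ge0$, and $n(z+y)\,n(z-y)\ge n(z)^2e^{-|y|^2/q}$.** By the heat equation, $n$ is $q$ times the convolution of the positive measure $\Delta\psi$ with the density $\gamma$ of $\sqrt q\,\Gamma$. Now use $\gamma(x+y)\gamma(x-y)=\gamma(x)^2e^{-|y|^2/q}$ and the Cauchy–Schwarz inequality.

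3. **For each $u$, the mean of $n(u+i\theta)$ over $\theta$ is at most $Lq$.** This mean is $s\,\partial_s\mathbb E N_F(u+sG_1)\le sL\,\mathbb E|G_1|$, with $s=\sqrt q$.

Define $f(\theta)=\Pr[n(G_1+i\theta)\ge e^{-2}]$. By property 3 and Markov's inequality, its Haar mean is at most $e^2Lq<\frac18$.

Let $z=u+i\theta\in Z$. We have $|\Gamma|^2\le4q$ with probability at least $\frac12$. In that event, one of $n(z\pm\Gamma)$ is at least $e^{-2}$, by properties 1 and 2. By symmetry, $\Pr[n(z+\Gamma)\ge e^{-2}]\ge\frac14$. The laws of $G_1$ and $u+G_1$ are at total variation distance at most $|u|$. Hence
$$\mathbb Ef(\theta+G)=\Pr[n(i\theta+\Gamma)\ge e^{-2}]\ge\tfrac14-|u|.$$

Carry out this construction for every embedding of $K'$. Since $F$ vanishes on $C$, the last inequality holds everywhere on $\mathcal S$. Lemma 3.2(i) and a Gaussian average give $\int|u|\,d\nu\ll\varepsilon\sqrt q\le\sqrt\varepsilon$. Proposition 3.4 now yields
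$$\tfrac14-\tfrac18\ll q^2\sqrt\varepsilon\,\log(1/\varepsilon).$$
This first gives $\varepsilon^{1/4}\gg q^{-2}$, so that $\log(1/\varepsilon)\ll\log q$. It then gives $\varepsilon\gg q^{-4}(\log q)^{-2}$, which is the assertion because $L=1/(100q)$. ∎

## 4. Proofs of the lower bounds

*Proof of the inequality in Theorem 1.2.* Use the notation of §2.1 for $Y=U_X$, with a torsion point $y$ as origin. Let $\Lambda\subset\mathbb Z^p$ be the group of $\lambda$ such that $t^\lambda$ is constant on $X$.

Let $\lambda\in\Lambda$ be nonzero, and write $\lambda=\sum_ik_ib_i$ with $k\in\mathbb Z^N$. The monomial $x^k=y^kt^\lambda$ is constant on $X$. Its value lies in $K$, because $X$ is defined over $K$. It is not a root of unity, because $U_X$ is minimal. Lemma 2.3 therefore gives
$$m(K)\le\hat h(t^\lambda)\le\|\lambda\|_Q\,\hat h(x)\qquad\text{for all }x\in X.\tag{4.1}$$

Let $\operatorname{div}F$ realize $\omega(X;U_X)$. Monomials whose exponents are distinct modulo $\Lambda$ are linearly independent on the translate $X$. As $F$ vanishes on $X$, two of its exponents differ by a nonzero $\lambda\in\Lambda$. Corollary 2.2 gives $\|\lambda\|_Q\le\kappa\,\omega(X;U_X)/\deg U_X$, and (4.1) concludes. ∎

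*Proof of Corollary 1.5.* The group $\Lambda$ is saturated of rank $k$. Let $\pi$ be the projection of $\mathbb R^p$ along $\Lambda_{\mathbb R}$, and normalize volumes by the lattices $\Lambda$ and $\mathbb Z^p/\Lambda$. Then $\deg X=n!\operatorname{Vol}(\pi Q)$. By Fubini's theorem, some fiber $\Phi$ of $\pi|_Q$ has volume at least
$$v=\frac{\operatorname{Vol}Q}{\operatorname{Vol}\pi Q}=\frac{n!\,\deg U_X}{p!\,\deg X}.$$
For $s>v^{-1/k}$, Blichfeldt's theorem gives a nonzero $\lambda\in\Lambda\cap s(\Phi-\Phi)$. Then $\|\lambda\|_Q\le s$, and we apply (4.1). ∎

**Proposition 4.1.** *Let $X$ be a variety and $q=\dim V_X$. If a nonzero regular function $F$ on $V_X$ vanishes on $X$, then $\hat\mu^{\rm ess}(X)\,D(F)\gg q^{-7}$.*

*Proof.* Since $X\ne V_X$, we have $1\le\dim X<q$. Let $\rho>0$ and put $\mu=q\,\hat\mu^{\rm ess}(X)+\rho$. By Lemma 2.4, there is a curve $C\subset X$ with $V_C=V_X$ that has infinitely many points of height at most $\mu$. Take one of them as the origin of $V_X$. In the coordinates $t$, no nontrivial character is constant on $C$.

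Let $Q$ be the polytope of $V_X$. John's theorem gives a Euclidean norm with $\|\cdot\|_Q\le\|\cdot\|_E\le\sqrt q\,\|\cdot\|_Q$. By Lemma 2.3, hypothesis (3.1) holds with $\varepsilon=2\mu$. Proposition 3.1, with $L=\sqrt q\,D(F)$, gives $\mu D(F)\gg q^{-11/2}(\log q)^{-2}$. Letting $\rho\to0$, we obtain
$$\hat\mu^{\rm ess}(X)\,D(F)\gg q^{-13/2}(\log q)^{-2}\gg q^{-7}.\qquad∎$$

*Proof of Theorem 1.3.* Assertion (a) follows from Proposition 4.1 and Corollary 2.2, since $\kappa\le q$.

For (b), let $\operatorname{div}F$ realize $\omega(X;U_X)$. By Corollary 2.2, $D(F)\le p\,\omega(X;U_X)/\deg U_X$.

Suppose first that $F$ does not vanish identically on $V_X$. Restriction of characters maps the polytope of $U_X$ onto that of $V_X$, so $D(F|_{V_X})\le D(F)$. We apply Proposition 4.1 and use $m(K)\le\log2$.

Suppose now that $F$ vanishes on $V_X$. Then $\omega(V_X;U_X)\le\omega(X;U_X)$. The translate $V_X$ is Galois stable, hence defined over $K$, and $U_{V_X}=U_X$. Since $\hat\mu^{\rm ess}(X)\ge\hat\mu^{\rm abs}(V_X)$, Theorem 1.2 applied to $V_X$ concludes. ∎

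## 5. On the optimality of the constants

The following proposition completes the proof of Theorem 1.2.

**Proposition 5.1.** *Fix a number field $K$ and integers $0\le n<p\le N$, excluding the case $n=0$, $p=N\ge2$. Over the translates $X\subset\mathbb G_m^N$ defined over $K$ with $\dim X=n$ and $\dim U_X=p$,*
$$\inf_X\frac{\hat\mu^{\rm abs}(X)\,\omega(X;U_X)}{m(K)\deg U_X}=\frac1{\min(p,N+1-p)}.$$
*The infimum is attained when $n=p-1$.*

*Proof.* The lower bound was proved in §4. By Northcott's theorem there is $\gamma\in K^\times$ with $\hat h(\gamma)=m(K)$. Choose rational primes $\gamma_1,\dots,\gamma_{p-1}$ such that $\gamma,\gamma_1,\dots,\gamma_{p-1}$ are multiplicatively independent.

Put $\kappa=\min(p,N+1-p)$ and $t_0=1$. Given positive integers $M_0,\dots,M_{\kappa-1}$ with greatest common divisor $1$, let $U$ be the subtorus parametrized by the homogeneous coordinates
$$t_j\quad(0\le j<p),\qquad t_j\,t_p^{M_j}\quad(0\le j<\kappa),$$
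completed by $N+1-p-\kappa$ coordinates equal to $1$.

Its polytope is the region under the graph of an affine function on the standard $(p-1)$-simplex, with values $M_0,\dots,M_{\kappa-1},0,\dots,0$ at the vertices. Hence $\deg U=\sum_jM_j$. The divisor $\{t_p=\gamma\}$ of $U$ is open in a linear space. So every variety $X$ contained in it has $\omega(X;U)=1$.

*Suppose that $n\ge1$ or $p=1$.* Take all $M_j=1$, so that $\deg U=\kappa$. Put $k=p-n$, and for $M\ge1$ let
$$X=\{t_p=\gamma,\quad t_j^Mt_{j+1}=\gamma_j\ \ (1\le j<k)\}.$$
This is a translate of dimension $n$ defined over $K$, and $U_X=U$ by multiplicative independence. It has a point with $t_k=\dots=t_{p-1}=1$, at which $t_1,\dots,t_{k-1}$ have height $O(1/M)$. The height of that point is at most $m(K)+O(1/M)$, and it equals $m(K)$ when $k=1$. Let $M\to\infty$.

*Suppose that $n=0$ and $2\le p<N$.* Then $\kappa\ge2$. Take $M_0=M+1$ and $M_j=M$ for $j\ge1$, and let $X$ be the point $t=(\gamma_1,\dots,\gamma_{p-1},\gamma)$. Then $U_X=U$ has degree $\kappa M+1$, while $X$ has height at most $(M+1)m(K)+O(1)$. Again let $M\to\infty$. ∎

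For translates with $U_X=\mathbb G_m^N$, the constant in Theorem 1.2 is $1$. For general varieties it must tend to $0$ even in this case. The next example is a geometric variant of the familiar small numbers defined by trinomials.

**Example 5.2.** Let $N\ge2$, and let $x_0,\dots,x_N$ be the roots of the irreducible polynomial $T^{N+1}+aT+1$ over $\overline{\mathbb Q}(a)$. Let $X\subset\mathbb G_m^N$ be the curve with generic point $(x_0:\dots:x_N)$.

Above $a=\infty$, one root has valuation $1$ and the others have valuation $-1/N$. By transitivity of the Galois group, each root is the exceptional one at some place. So a monomial $\prod x_i^{\lambda_i}$ with $\sum\lambda_i=0$ is constant only if $\lambda=0$. Thus $V_X=\mathbb G_m^N$. Since $\sum x_i=0$, we have $\omega(X;V_X)=1$.

When $a$ is a root of unity, the roots are algebraic integers, and all their conjugates satisfy $|x|^N\le2$. Hence $\hat\mu^{\rm ess}(X)\le(\log2)/N$.

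**Question 5.3.** Does Theorem 1.3 hold with the exponent $1$ in place of $8$?
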